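# The roughening threshold of minimal energy surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the roughening transition of {100} minimal energy (ME) surfaces in bond-diluted cubic lattices of size $L$. It occurs at a dilution $q_c(L)$ of order $(\ln L)^{-3/2}$, given to leading order by a Gaussian isoperimetric ratio. The transition is sharp: for any $\delta>0$ the width tends to zero below $(1-\delta)q_c$ and to infinity above $(1+\delta)q_c$. The threshold $p_*\approx0.89$ found in simulations must therefore drift to 1 as $L$ grows. The proofs allow overhangs and cover all degenerate ground states.

---

Minimal cuts in random networks describe Ising domain walls and perfectly plastic yield, and serve as a model for slow cracks. Räisänen, Seppälä, Alava and Duxbury [1], following [2], reported that in three dimensions these surfaces are nearly flat when the bond concentration exceeds $p_*\approx0.89$, and algebraically rough below it. Scaling arguments suggest instead that flatness is lost beyond a length $\exp(C/\Delta)$, with $\Delta$ the variance of the disorder [3], and later simulations were analysed in terms of a crossover [4]. This would give $1-p_*\sim1/\ln L$.

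Rigorous work has dealt with neighbouring problems. Bovier and Külske [5] excluded translation-covariant states in a solid-on-solid approximation at positive temperature, without a length scale. Bassan, Gilboa and Peled [6] proved flatness at weak disorder in four or more dimensions. Algebraic roughness is known for real-valued harmonic surfaces, which have no lattice pinning [7]. The closest result is that of Ding and Wirth [8], who determined the logarithm of the correlation length of the planar random-field Ising model up to a constant factor. Here we treat the three-dimensional minimal cut itself, and determine its threshold up to a factor $1+o(1)$.

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$, with $L$ a power of two, and put $n=\ln L$. Each bond of $\Lambda\times\mathbb Z$ is independently present ($c_e=1$) with probability $p$, or absent ($c_e=0$) with probability $q=1-p$. A surface is the edge boundary $S(U)$ of a set $U$ containing all sufficiently low sites and no sufficiently high ones. Its energy is $F(U)=\sum_{e\in S(U)}c_e$. We call it *connected* if $U$ and its complement are connected.

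Write $P_k=\{z\le k\}$, and let $E_*$ be the minimum of $F$ over $P_0\subset U\subset P_{L-1}$. An ME surface is any connected minimizer. A vertical bond joining heights $z$ and $z+1$ has level $z_e=z$, and the width $w$ is defined by
$$w^2=L^{-2}\min_h\sum_{\text{vertical }e\in S(U)}(z_e-h)^2 .$$
Without overhangs this is the usual variance of the height.

For $f:\Lambda\to\mathbb R$ put $f(A)=\sum_{x\in A}f(x)$ and
$$\|f\|=\max_{\emptyset\ne A\subsetneq\Lambda}\frac{\big|f(A)-f(\Lambda)|A|/L^2\big|}{|\partial A|},$$
where $\partial A$ is the edge boundary. With $g$ a field of independent standard Gaussians, define
$$m_L=\mathbb E\|g\|,\qquad q_c(L)=\frac1{2m_L^2}.$$

**Theorem.** *We have $q_c\asymp(\ln L)^{-3/2}$. Fix $\delta\in(0,1)$ and let $L\to\infty$, with $q$ allowed to depend on $L$.*

*(a) If $q\le(1-\delta)q_c$, then with probability tending to one every ME surface has $w^2\le C(\ln L)^{-1/2}$.*

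*(b) If $(1+\delta)q_c\le q\le1/4$, the smallest width of an ME surface tends to infinity in probability. With probability tending to one, every ME surface has $w^2\ge c\,q^{2/3}\ln L$.*

The proof first reduces the energy to one planar random-field problem per layer, which gives (a). For (b) we show that above $q_c$ there is a scale at which surfaces are still flat but steps cost almost nothing. Such steps allow any surface of bounded width to be improved.

Besides standard concentration inequalities and the Berry–Esseen theorem, we use one published estimate, from [8] and going back to [9,10]. For a square $Q_N\subset\mathbb Z^2$ of side $N\ge3$,
$$\mathbb E\max_{\emptyset\neq A\subset Q_N}|g(A)|/|\partial A|\asymp(\ln N)^{3/4}.\tag{1}$$
On the torus, a set with $|A|\le L^2/2$ satisfies $|A|\le|\partial A|^2$ and $|A|\le L|\partial A|$. It meets a coordinate line in at most $|\partial A|+|A|/L$ sites, so cutting the torus open changes its perimeter by a bounded factor. Hence $m_L\asymp n^{3/4}$. By Gaussian concentration, $\|g\|=m_L+O(\sqrt n)$ w.h.p.

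Here "w.h.p." means with failure probability below any prescribed power of $L$, after adjusting constants. All statements concern heights $|z|\le L^2$, so union bounds over positions are harmless. A $t$-block is a square of the dyadic tiling of $\Lambda$ with side $t$, and scales are rounded to powers of two. The *size* of a set is the side of the smallest cube containing it.

We begin with the area of a surface.

**Lemma 1.** *Let $q\le1/4$ and $\bar q=\max(q,q_c)$. W.h.p. every connected surface with $F\le L^2$ has at most $25L^2$ bonds, and at most $C\bar qL^2$ of them are absent. In particular its area is at most $(1+C\bar q)L^2$.*

*Proof.* We use Ruelle's count [11]. Start from one dual plaquette of the surface. While some edge lies in an odd number of chosen plaquettes, add one of the at most three others at the first such edge. When no odd edge remains, the chosen set is a cut, and by connectedness it is the whole surface. So at most $3^b$ surfaces of area $b$ contain a given plaquette.

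Each has $F\le L^2$ with probability at most $20^{L^2}(q+p/20)^b$. Since $3(q+p/20)<7/8$ and $20(7/8)^{25}<1$, the first claim follows. It implies the second unless $\bar q$ is small.

For small $\bar q$, divide each layer into $t$-blocks with $\bar qt^2$ a small constant, and assign each bond to its first endpoint. The blocks met by the surface form a connected family, say of $M\ge L^2/t^2$ blocks. A given family holds $M/100$ absent bonds with probability at most $(300e\bar qt^2)^{M/100}$, which beats the $C^M$ choices of family.

Let the surface have $N$ absent, $N_v$ vertical and $N_h$ horizontal bonds. If a block's vertical bonds are only partly cut, there is a cut horizontal bond in it or just above it. Thus $100N\le M\le N_v/t^2+2N_h$. Also $N_v\ge L^2$ and $N_v+N_h\le L^2+N$. Together these give $N\le C\bar qL^2$. ∎

Next we isolate the small defects caused by dilution. In Lemmas 2–4 we assume $q\le C_0q_c$ with $C_0$ fixed, and use the scales $D\simeq n$ and $s\simeq n^{9/8}$. By the binomial tail bound, w.h.p. only $o(n)$ absent bonds touch any $s$-block of a layer.

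Call a horizontal square of side $m\le10D$ *crowded* if at least $m+3$ absent bonds touch it, and call those bonds *dense*. Let $X(\Omega)$ count the dense bonds touching $\Omega$. We claim that w.h.p., for all boxes $\Omega$,
$$X(\Omega)\le C\,(n^{-11/2}|\Omega|+n)/\ln n.\tag{2}$$

To see this, select from the relevant crowded squares, largest first, a maximal family with no common bonds. Attach each remaining counted bond to a selected square that blocked its own. This covers the counted bonds by disjoint groups. A group has $j\ge4$ bonds and lies within a bounded number of layers, and within horizontal distance $C\min(j,D)$, of a site of $\Omega$. There are at most $|\Omega|(C\min(j,D))^j$ such groups. With $u=n^{1/8}$ we have $quD\to0$, so
$$\mathbb E\,u^{X(\Omega)}\le\exp\Big(|\Omega|\sum_{j\ge4}\big(Cqu\min(j,D)\big)^j\Big)\le\exp(Cn^{-11/2}|\Omega|).$$
Markov's inequality gives (2).

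Let $c_k(x)$ be the vertical bond of level $k$ in column $x$, and write $U_z\subset\Lambda$ for the section of $U$ at height $z$. Replacing $|1_{U_z}-1_{U_{z+1}}|$ by the signed difference gives, for $V=U\triangle P_k$,
$$F(U)-F(P_k)\ge\sum_z\big[c(\partial V_z)\pm(c_z-c_{z-1})(V_z)\big],\tag{3}$$
with the plus sign for $z>k$.

A planar component of size $m\le10D$ has perimeter at least $2m+2$. Either at most $m+2$ absent bonds touch it, or all those touching it are dense. So when the components of $V_z$ have size at most $10D$, the $z$ term of (3) is at least $|\partial V_z|/4-X(V_z)$. For connected $V$ of size at most $10D$ it follows that
$$F(P_k\triangle V)-F(P_k)\ge\tfrac12\,\mathrm{size}(V)-2X(V).$$
Call such a $V$ *active* if the left side is nonpositive for some $k$. Let $\mathcal B$ be the union of all active sets, and call its components *defects*.

In a connected union $K$ of active sets, choose pairwise non-adjacent members, largest first. Their tripled bounding cubes cover $K$, so
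$$\mathrm{size}(K)\le12X(K).\tag{4}$$
A defect larger than $D$ would contain such a union of size between $D$ and $11D$, contradicting (2). Thus w.h.p. all defects have size $o(D)$. Moreover, the sizes of those meeting any $Cs\times Cs\times CD$ box sum to $o(D)$.

Let $B_k$ be the smallest minimizer of $F(U)+\epsilon|U\triangle P_k|$, for infinitesimal $\epsilon>0$, among sets equal to $P_k$ off $\mathcal B$. Submodularity of $F$ gives $B_k\subset B_{k+1}$. Defects are optimized separately, and only those meeting layer $k$ or $k+1$ are changed.

A defect $K$ gains at most $2X(K)$. Credit this gain to one of its columns by a translation-invariant rule, and let $\gamma_k(x)$ be the total credited to $x$. Then
$$F(B_k)=e_k(\Lambda),\qquad e_k=c_k-\gamma_k.$$
Energies add over the components of $U\triangle P_k$, and inactive components can be deleted. Therefore
$$F(U)\ge F(B_k)\quad\text{if all components of }U\triangle P_k\text{ have size}\le10D,\tag{5}$$
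and the inequality is strict unless $U\triangle P_k\subset\mathcal B$.

The effective random field $f_z$ of layer $z$ is $e_z-e_{z-1}$ averaged over $s$-blocks. Let $\partial^\circ U_z$ denote the edges of $\partial U_z$ with both ends off $\mathcal B$.

**Lemma 2.** *W.h.p., to every surface correspond sets $A_z\subset\Lambda$ such that, for every $k$,*
$$F(U)\ge F(B_k)+\sum_z\big[(1-o(1))|\partial A_z|+f_z(A_z)-f_z(\Lambda)1_{z\le k}\big].\tag{6}$$
*They have the following properties.*

*(i) $\partial A_z$ lies within distance $3D$ of $\partial^\circ U_z$.*

*(ii) In a $D$-block $Q$, the sets $A_z$ and $U_z$ differ on at most $CD|\partial^\circ U_z\cap7Q|+o(D^2)$ sites.*

*(iii) If all $\partial A_z$ are empty and (6) is an equality, then $U_z=A_z$ off $\mathcal B$.*

*Proof.* Put $Y^z=(U\cap B_z)\cup B_{z-1}$. Submodularity gives
$$F(U\cap B_z)-F(U\cap B_{z-1})\ge F(Y^z)-F(B_{z-1}).$$
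The left side telescopes, so it suffices to treat one $Y=Y^z$.

Only defects meeting layers $z-1,z,z+1$ matter. The *shadow* of a defect is a smallest square of columns containing it and its neighbours. An edge of $\partial Y_z$ is *free* if it avoids all shadows. A $D$-block $Q$ is *busy* if $3Q$ contains at least $D/10$ free edges.

Suppose $Q$ is not busy. Then one of the $D$ concentric square rings in $3Q\setminus Q$ avoids all shadows and has $Y_z$ constant on it. On its columns $Y$ agrees with $B=B_z$ or with $B=B_{z-1}$. Replace $Y$ by $B$ inside the ring. Applying (5) to the set equal to $Y$ inside and $B$ outside shows that the energy does not increase. It decreases strictly if a site off $\mathcal B$ changes.

This operation creates no free edges. A later ring either meets a treated square, and then has the same type, or encloses it, or bounds a disjoint square. So we can continue until every non-busy block lies inside a ring within which $Y$ equals $B_z$ or $B_{z-1}$.

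Now reset each defect whose shadow meets a non-busy block to the corresponding plane, $P_z$ or $P_{z-1}$. Call the result $Y'$ and put $A=A_z=Y'_z$. Let $N_b$ be the number of blocks that are still busy. Adjacent non-busy blocks have the same type, so each edge of $\partial A$ touches a busy block. This gives (i). All remaining free edges belong to $\partial A$, so $N_b\le C|\partial A|/D$.

The reset raises the energy by at most $\gamma_z(A)+\gamma_{z-1}(\Lambda\setminus A)+o(D)N_b$. Apply (3) to $Y'$ with $k=z-1$. Layers other than $z$ contribute at least $-o(D)N_b$, and $c(\partial A)\ge|\partial A|-o(D)N_b$. Hence
$$F(Y)-F(B_{z-1})\ge|\partial A|+(e_z-e_{z-1})(A)-o(D)N_b.$$
Block averaging changes the field term by $o(D)$ for each $s$-block on which $1_A$ is not constant, and each such block contains a busy one. This proves (6), and the strictness noted above gives (iii).

For (ii), take a changed column outside the shadows and walk along its row to the ring that first changed it. The walk meets a free edge or a shadow within $3D$ steps. Only $o(D)$ rows meet shadows in $7Q$, so (ii) follows. ∎

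The effective field is Gaussian to the accuracy we need. Put $\sigma^2=2pq=O(n^{-3/2})$.

**Lemma 3.** *For each $z$ there is a coupling with $\|f_z-\sigma g\|=o(1)$ w.h.p. Also, w.h.p. all $F(B_k)$ agree to within $o(L)$.*

*Proof.* Let $u^t$ denote the average of a field $u$ over $t$-blocks. The isoperimetric inequality inside each $2t$-block gives, for any constant $b$,
$$\|u^t-u^{2t}\|\le\frac Ct\max_{t\text{-blocks }Q}|u(Q)-b|.\tag{7}$$

First take $u=\gamma_k$. By (2), $\gamma_k(Q)\le Cn$ for $t\le t_1=n^{11/4}$, so the scales from $s$ to $t_1$ contribute $O(n/s)$. Discard defects larger than $D$ and truncate the $t_1$-block sums at $Cn$. W.h.p. this changes nothing. It makes these sums identically distributed, and independent for non-touching blocks. By Hoeffding's inequality each larger scale contributes at most $Cn^{3/2}/t_1=Cn^{-5/4}$. There are $O(n)$ scales, so $\|\gamma_k^s\|=o(1)$.

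Next take $u=c_z-c_{z-1}$. Bernstein's inequality bounds (7) by $C(\sigma\sqrt n+n/t)$, and for $\sigma g$ the bound is $C\sigma\sqrt n$. If $q<n^{-4}$, summing over scales shows that both $\|u^s\|$ and $\|\sigma g\|$ are $o(1)$.

Otherwise these bounds dispose of the scales up to $n^{22}$. Couple the standardized sums of $u$ and $g$ over $n^{20}$-blocks by quantiles. By Berry–Esseen their distribution functions differ by $O(n^{-18})$. Their difference therefore has first absolute moment $O(n^{-9})$, by Chebyshev's inequality. Its fourth moment is bounded, so its variance is $O(n^{-6})$. It is also $O(\sqrt n)$ w.h.p. After truncation, Bernstein's inequality bounds (7) for $u-\sigma g$ at $t=bn^{20}$ by $C\sigma(n^{-5/2}+n^{3/2}/b)$. The sum over dyadic $b\ge n^2$ is $o(1)$.

The Hoeffding and Bernstein bounds at $t=L$ give the last assertion. ∎

*Proof of (a).* Here $\sigma m_L\le1-\delta/2$, so w.h.p. $\|f_z\|\le1-\delta/3$ for all $z$. Let $U$ be an ME surface and put $\nu_z=|A_z|/L^2$. Summation by parts in (6) gives
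$$F(U)\ge\sum_k(\nu_k-\nu_{k+1})F(B_k)+\frac\delta4\sum_z|\partial A_z|.$$

Since $Dq_c\to0$, Lemma 1 and Lemma 2(ii) give $|A_z\triangle U_z|=o(L^2)$. We cannot have both $\nu_k\le1/4$ and $\nu_{k+1}\ge3/4$, because a third of the columns would then be cut three times, contrary to Lemma 1. Isoperimetry therefore gives
$$(\nu_{k+1}-\nu_k)_+\le C(|\partial A_k|+|\partial A_{k+1}|)/L.$$
Using the last assertion of Lemma 3, we obtain
$$F(U)\ge\min_{-D\le k\le L+D}F(B_k)+\frac\delta5\sum_z|\partial A_z|.$$

W.h.p. the sequence $F(B_k)$ coincides with a stationary sequence whose range of dependence is $CD$. So with probability $1-O(D/L)$ the minimum is attained at some $k\in[D,L-D]$, where $B_k$ is an admissible competitor.

Then every $\partial A_z$ is empty, $\nu_z$ drops once from 1 to 0, and (6) is an equality. Thus $U\triangle P_k\subset\mathcal B$ for some $k$. Since $U$ is connected, only defects meeting layer $k$ or $k+1$ are involved. By (2) and (4),
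$$L^2w^2\le C\sum_K\mathrm{size}(K)^5\le CD^4\,n^{-11/2}DL^2\le Cn^{-1/2}L^2.\qquad∎$$

We turn to the rough side. The next lemma finds a scale at which closed steps are still unfavourable, while a long open step is almost free.

**Lemma 4.** *Let $(1+\delta)q_c\le q\le C_0q_c$. There is $\alpha=\alpha(\delta,C_0)\in(0,1/10]$ with the following property. For each $\eta\in(0,1)$ there are a constant $a>0$ and a scale $D\le r\le L^{1-3\alpha}$ such that, with $R=re^{\sqrt n}$ and $\ell=re^{\sqrt n/2}$, w.h.p. for all $z$:*

*(i) $|f_z(A)|\le(1-a)|\partial A|$ whenever $A$ lies in a square of side $R$.*

*(ii) Take a rectangle $\mathcal R$ with sides between $10r$ and $\ell$, and one of its sides, of length $l$. There is a set $A$, differing from $\mathcal R$ only within distance $r$ of that side, such that*
$$|\partial A|+f_z(A)\le|\partial\mathcal R|-l+3\eta\ell.$$
*Moreover $\partial A$ is contained in a connected curve of length at most $C\ell/a$.*

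*Proof.* By Lemma 3 we may replace $f_z$ by $G=\sigma g$, at a cost $o(|\partial A|)$. For large $L$ we have $\sigma m_L\ge1+\delta/3$.

For a closed polygon, let $G$ also denote the integral of the field against its winding number. Close an open dual-lattice path $\pi$ by its chord. Paths may intersect themselves. Define
$$\Psi_r(v)=\frac1r\,\mathbb E\max\{G(\pi):\pi\text{ goes from }0\text{ to }v\text{ in at most }r\text{ steps}\},$$
$$\mu_\eta(r)=\max_v\big[\Psi_r(v)+\eta|v|_1/r\big].$$

By the isoperimetric inequality, each $G(\pi)$ has standard deviation at most $C\sigma r$. So w.h.p. the maximum is within $C\sigma r\sqrt n=o(r)$ of its mean for all endpoints, and every lattice triangle of diameter $O(r)$ has $|G|=o(r)$. There are at most $5^D$ paths with at most $D$ steps, so $\mu_0(D)\le C\sigma\sqrt D=o(1)$.

Take a closed path in a square of side $O(r')$, and cut it into $N$ pieces of at most $r$ steps, with displacements $v_i$. Replace each piece by its chord, and then by an L-shaped path on the grid of mesh $r/D$. The second replacement involves a bounded number of triangles per piece.

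The winding number of the resulting grid path is constant on blocks, whose field sums are independent Gaussians. Applying (1) and concentration to its level sets gives
$$G(\pi)\le\sum_i\big[r\Psi_r(v_i)+\kappa|v_i|_1\big]+o(Nr),\qquad\kappa=C\sigma\big(\ln(r'/r)\big)^{3/4}.\tag{8}$$

We use (8) in three ways. First, an open path of at most $r'$ steps can be closed by a grid path, at the price of a few triangles and at most twice the grid length. Hence
$$\mu_0(r')\le\mu_{2\kappa}(r)+o(1).\tag{9}$$
Second, traversing each loop of $\partial A$ exactly $r$ times gives, for $A$ in a square of side $r'$,
$$|G(A)|\le\big(\mu_0(r)+\kappa+o(1)\big)|\partial A|.\tag{10}$$
Third, on the torus the rounded loops still bound an integer-valued function, and subtracting the mean field changes each piece by $o(r)$. The same argument with $r'=L$ thus gives $\|G\|\le\mu_0(r)+\kappa+o(1)$. For $r=L^{1-3\alpha}$ we have $\kappa\le C\alpha^{3/4}$. So $\mu_0(L^{1-3\alpha})>1$ if $\alpha$ is small enough.

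Choose scales $D=r_0<\dots<r_j=L^{1-3\alpha}$ with $2\kappa\le\eta/2$ between neighbours. The number $j$ can be taken independent of $L$. By (9) and convexity in $\eta$,
$$\mu_0(r_{i+1})\le\tfrac12\big[\mu_0(r_i)+\mu_\eta(r_i)\big]+o(1).$$
As long as $\mu_\eta(r_i)\le1$, the margin $1-\mu_0$ is at worst halved at each step, up to $o(1)$. This cannot continue up to $r_j$.

Let $r$ be the first $r_i$ with $\mu_\eta(r_i)>1$. Then $\mu_0(r)\le1-2a$, where $a=2^{-j-2}$. For $r'=R$ we have $\kappa=o(1)$, so (10) proves (i).

At this scale some $v$ satisfies $r-r\Psi_r(v)<\eta|v|_1$, and necessarily $|v|_1\ge2ar$. By symmetry take $v_1\ge|v_2|$, with the first axis along the chosen side. Replace that side by a chain of paths minimizing $G$, with displacements alternately $(v_1,v_2)$ and $(v_1,-v_2)$.

There are at most $2l/|v|_1$ pieces. For each, length plus field is at most $\eta|v|_1+o(r)$. The rectangle, the triangles under the chords and the leftover segment contribute $o(\ell)$. So the winding number $\psi$ of the new curve satisfies the bound in (ii), with total variation in place of perimeter.

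Decompose $\psi$ into level sets. By (i), the sets $\{\psi\ge b\}$ for $b\ge2$ and $\{\psi\le b\}$ for $b\le-1$ contribute nonnegative energy. Hence $A=\{\psi\ge1\}$ works. ∎

Now let $1\le W\le\sqrt n$. Let $\mathcal C_k$ be the class of connected surfaces in $\Lambda\times\mathbb Z$ with area at most $25L^2$ and $\sum(z_e-k)^2\le9W^2L^2$. Let $U^k$ be a uniformly chosen minimizer of $F$ in $\mathcal C_k$. Its joint law with the bonds is covariant under all translations. If $h(x)$ is the largest value of $|z_e-k|$ over cut bonds in column $x$, then $\mathbb Eh(x)^2\le9W^2$.

**Lemma 5.** *Let $H\ge W$, and let $\mathcal A\subset\Lambda$ be a deterministic union of $\ell$-blocks. There is a surface $U_{\mathcal A}$, equal to $U^{k+H}$ over $\mathcal A$ and to $U^k$ elsewhere except on blocks bordering $\partial\mathcal A$, with*
$$\mathbb EF(U_{\mathcal A})\le\mathbb EF(U^k)+C\eta H|\partial\mathcal A|,\tag{11}$$
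*where $C$ is absolute. This holds for any $q$ with $\eta=\ell=1$. In the setting of Lemma 4, with $W$ and $H$ fixed and $L$ large, it holds with the $\eta$ and $\ell$ of that lemma.*

*Proof.* The mean energy per column is the same for $U^k$ and $U^{k+H}$. A vertical wall between them costs at most $H+6W$ per unit length on average. This proves the first case. In the second case we use the same wall if one of the w.h.p. events fails.

We first show that $U=U^k$ is flat on scale $\ell$. Filling in the finite components of $B_k$ and of its complement gives a member of $\mathcal C_k$, so $F(U)\le F(B_k)$.

Put $A'_z=A_z\triangle(P_k)_z$. Cutting $A'_z$ along a suitably placed grid of mesh $R$ adds at most $4|A'_z|/R$ to its perimeter. So (6) and Lemma 4(i) give
$$\frac a2\sum_z|\partial A_z|\le\frac4R\sum_z|A'_z|.$$
At most $|A'_z|/D^2+|\partial A_z|$ of the $D$-blocks meet $A'_z$. Summing Lemma 2(ii) over them gives
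$$|A'_z|\le2|U_z\triangle(P_k)_z|+CD|\partial U_z|+D^2|\partial A_z|.$$
By Lemma 1, $D\sum_z|\partial U_z|=o(L^2)$. Hence $\sum_z|\partial A_z|\le CWL^2/(aR)=o(L^2/\ell)$.

On any fixed number of layers, $U_z$ and $A_z$ differ at $o(L^2)$ sites. The distant layers are controlled by $\mathbb Eh^2\le9W^2$. Writing $U(x)\subset\mathbb Z$ for a column of $U$, we conclude that
$$\mathbb E|U(x)\triangle U(y)|=o(1)\quad\text{uniformly for }|x-y|_1\le4\ell.\tag{12}$$

Let $\mathcal N$ be the union of the blocks bordering $\partial\mathcal A$. For such a block $Q$, let $U$ be the surface assigned to it, and let $k(Q)$ be its lowest cut level in a corner column. That column is cut more than once with probability $O(q)$. By (12) and Cauchy–Schwarz, $U$ differs from $P_{k(Q)}$ along the rim of $Q$ at $o(\ell)$ sites on average.

Apply (6) to the surface equal to $U$ over $Q$ and to $B_{k(Q)}$ elsewhere. By Lemma 2(i,ii), its sets $A'_z$ lie within $CD$ of $Q$. By Lemma 4(i), its energy is then at least $F(B_{k(Q)})$. The defects along the rim at this level have total volume $o(\ell)$, by (2) and (4). So the energy of $U$ over $Q$ is at least $e_{k(Q)}(Q)$, up to an error of mean $o(\ell)$.

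We rebuild the surface over $\mathcal N$ from a height function $\varphi$, initially equal to $k(Q)$ on each $Q$. In every defect whose shadow lies in the interior of a terrace $\{\varphi=k'\}$, we insert $B_{k'}$. The energy over $\mathcal N$ is at most
$$\sum_xe_{\varphi(x)}(x)+\sum_{x\sim y}|\varphi(x)-\varphi(y)|,$$
plus the gains lost near steps and rims. For a unit step contained in a curve of length $O(\ell)$, that loss is $o(\ell)$. So is the error made in replacing $e_z-e_{z-1}$ by $f_z$. By (12), all block sides outside $\partial\mathcal A$ cost $o(\ell)$ on average.

Consider a side in $\partial\mathcal A$ across which $\varphi$ jumps by $j$. We have $\mathbb Ej\le7H$ and $\mathbb Ej^2\le CH^2$. If $j>n$, keep the wall, at mean cost $o(\ell)$.

Otherwise draw nested rectangles $\mathcal R_1\supset\dots\supset\mathcal R_j$ in the lower block, based on that side. Give $\mathcal R_i$ depth $10r(j-i+1)$ and margins $10r(2n+i)$ from the corners. Rectangles belonging to different sides are then well separated. Modify the far side of $\mathcal R_i$ by Lemma 4(ii) in layer $k(Q)+i$, and raise $\varphi$ by one on the resulting set. The sets remain nested.

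Each unit step now costs at most $3\eta\ell+O(rn)+o(\ell)\le4\eta\ell$. Summing over the sides proves (11). ∎

It remains to choose $\mathcal A$ so as to gain energy. We use the triangle construction of [8], including its device of testing only part of each triangle. The monotonicity used there is replaced by a penalty and an interpolation. From now on $q_c\le q\le1/4$.

Fix $\alpha\in(0,1/10]$ and a slab $|z-z_0|\le H_0$, with $H_0\le n$. Put $b_0=L^{1-\alpha}$ and $b_i=16^{-i}b_0$. Let $I\asymp\alpha n$ be the number of scales $b_i\ge L^{1-2\alpha}$, and put $\beta=I^{-1/2}$.

In each $b_0$-block we build a graph over the bottom side, one generation at a time. On each dyadic interval $J$ of length $b_i$ we either add a tent of slopes $\pm\beta$ ($\xi_J=1$) or add nothing ($\xi_J=0$). The derivatives of the tents are orthogonal, so the mean square slope is at most $\beta^2I=1$. Let $\mathcal A(\xi)$ consist of the $\ell$-blocks whose centres lie under the graphs. For every $\xi$,
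$$|\partial\mathcal A(\xi)|\le CL^2/b_0.$$

The *core* of $J$ consists of one segment of $\lfloor\beta b_i/10\rfloor$ columns for each abscissa in the middle half of $J$. Each segment starts $\beta b_i/10$ above the graph of the earlier generations.

The tent has height at least $\beta b_i/4$ there, and all later tents add at most $\beta b_i/30$. So for every $\xi$ the cores are disjoint. The core lies inside $\mathcal A$ if $\xi_J=1$ and outside if $\xi_J=0$. In both cases its distance from $\partial\mathcal A$ is at least $b_i/(CI)\gg\ell$.

Let $t_J$ be the number of columns in the core. Let $T_J$ be the set of bonds in the vertical rectangles formed by its segments and the slab. Define the deterministic weights
$$\lambda_J=t_J\sqrt{pq/|T_J|},\qquad\Gamma=\sum_J\lambda_J\asymp I^{3/4}\sqrt{q/H_0}\;\frac{L^2}{b_0}.$$
If a surface has $N^+$ present and $N^-$ absent bonds in $T_J$, set
$$d_J=(1-25N^+/t_J)_+\ \text{ if }\xi_J=1,\qquad d_J=N^-/(qt_J)\ \text{ if }\xi_J=0.$$
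Let $Z(\xi,c)$ be the minimum of $F+\sum_J\lambda_Jd_J$ over $P_0\subset U\subset P_{L-1}$.

The decisions are taken using a second bond configuration $c'$. Let $y_J$ be the standardized number of bonds of $T_J$ that are absent in $c'$. Put $\xi_J=1$ if $y_J+\zeta_J>0$, where the $\zeta_J$ are independent logistic variables, with density $\theta$.

**Lemma 6.** *If $c'$ is an independent copy of $c$, then $\mathbb EZ(\xi,c)\ge\mathbb EE_*+c_1\Gamma$, with $c_1>0$ absolute.*

*Proof.* For each bond let $c'_e=c_e$ with probability $\tau$, and let the two be independent otherwise. Put $\Phi(\tau)=\mathbb EZ-\mathbb EE_*$. Evaluating $d_J$ at a minimizer, we have
$$\Phi\ge\sum_J\lambda_J\mathbb Ed_J\ge0.$$
Let $\Delta_e$ and $\Delta'_e$ denote the value at 1 minus the value at 0 in $c_e$ and $c'_e$. Differentiating the product measure gives
$$\Phi'=pq\sum_e\mathbb E\,\Delta_e\Delta'_eZ.$$

A bond is tested at most once. If $e\in T_J$, changing $c'_e$ matters only when it reverses $\xi_J$. This has probability $(1+o(1))\,\theta(y_J)/\sqrt{pq|T_J|}$ over $\zeta_J$.

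Let $\xi^1$ and $\xi^0$ be the outcomes when $\xi_J$ is forced to 1 or 0 and the other decisions follow the rule. They depend neither on $\zeta_J$ nor on $c'$ in $T_J$. Let $S^1,S^0$ be the corresponding minimizing surfaces, and $d_J^1,d_J^0$ their penalties.

Deleting a cut bond lowers $F$ by 1, and raises the penalty for $\xi^1$ by $o(1)$. Restoring a bond cannot raise the penalty for $\xi^0$. Hence
$$\Delta_eZ(\xi^1)\ge\tfrac12\,1\{e\in S^1,\ c_e=1\},\qquad\Delta_eZ(\xi^0)\le1\{e\in S^0\text{ when }c_e\text{ is set to }0\}.$$
The probability of reversal does not depend on the pair $(c_e,c'_e)$. So inside the expectation the last indicator may be replaced by $q^{-1}1\{e\in S^0,\ c_e=0\}$. Summing over $e$ gives
$$-\Phi'\ge\sum_J\lambda_J\,\mathbb E\Big[\theta(y_J)\Big(\frac{1-d^1_J}{100}-2d^0_J\Big)\Big].$$

The logistic density is the product of the conditional probabilities of $\xi_J=1$ and $\xi_J=0$, so it is at most either of them. Also $y_J$ has mean 0 and variance 1, so $\mathbb E\theta(y_J)$ is bounded below. Therefore, for an absolute $c_2>0$,
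$$\Phi'\le-c_2\Gamma+2\sum_J\lambda_J\mathbb Ed_J\le-c_2\Gamma+2\Phi.$$
Since $\Phi(1)\ge0$, integration gives $\Phi(0)\ge c_2\Gamma/3$. ∎

*Proof of (b).* Suppose that with probability at least $1/L$ some ME surface has $w\le W$. By Lemma 1 it then lies in some $\mathcal C_k$.

The minimum of $F$ over a fixed class of surfaces of area at most $25L^2$ is a concave, $5L$-Lipschitz function of the bonds. By Talagrand's inequality [12], it is w.h.p. within $CL\sqrt n$ of its mean. This applies to $F(U^k)$ and, by Lemma 1, to $E_*$. Hence
$$\mathbb EF(U^k)\le\mathbb EE_*+CL\sqrt n.\tag{13}$$

Take $k=L/2$. The slabs centred at $z_0=k+H$, with $H=3mH_0$ and $1\le m\le M$, are disjoint. By Lemma 1, one of them contains on average at most $CqL^2/M$ absent bonds of $S(U^k)$. Use this slab in Lemma 6.

Since $\xi$ is independent of $c$, Lemma 5 supplies the competitor $U_{\mathcal A(\xi)}$. We truncate it to the sample at the best levels in the top and bottom quarters. This costs at most $C|U_{\mathcal A}\triangle P_k|/L$, whose mean is $O(nL)$.

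If $\xi_J=0$, horizontal stationarity gives $\mathbb Ed_J\le C/M$.

Now let $\xi_J=1$. W.h.p. each rectangle of $T_J$, of width $l$ say, has $l/25$ edge-disjoint present paths from bottom to top. Otherwise, by Menger's theorem, some dual path of length $b\ge l$ would have fewer than $b/25$ present bonds. From a given starting point, this has probability at most $C\,20^{b/25}(7/8)^b$.

Each of these present paths is cut by $U^{k+H}$, unless $h\ge H_0$ in one of its end columns. We may take the paths to start in distinct columns and to end in distinct columns. So $\mathbb Ed_J\le CW^2/H_0^2+o(1)$.

Combining these bounds with Lemma 6, (11) and (13) yields
$$c_1\Gamma\le CnL+C\eta MH_0\frac{L^2}{b_0}+C\Big(\frac{W^2}{H_0^2}+\frac1M+o(1)\Big)\Gamma.$$
Take $M$ and $H_0/W$ to be large absolute constants. Since $nL=o(\Gamma)$, we find
$$W^2\ge c\,\alpha\,\eta^{-4/3}q^{2/3}n,\tag{14}$$
with $c$ absolute.

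By passing to subsequences we may assume that $q/q_c$ either tends to infinity or stays bounded. In the first case take $\eta=1$ and $\alpha=1/10$. Then (14) fails when $W^2$ is a small multiple of $q^{2/3}n$, and this quantity diverges.

In the second case $q^{2/3}n\asymp1$, and Lemma 4 allows any $\eta>0$ with $\alpha$ fixed. For each fixed $W$, (14) then fails once $\eta$ is small enough. Both assertions of (b) follow. ∎

In summary, {100} ME surfaces in the diluted cubic lattice pass from vanishing to diverging width at
$$p_*(L)=1-\frac{1+o(1)}{2m_L^2},\qquad m_L\asymp(\ln L)^{3/4}.$$
The roughening length at weak dilution is therefore $\exp[\Theta((1-p)^{-2/3})]$, much shorter than the scaling estimate. No fixed $p\in[3/4,1)$ gives a bounded width. The error terms decay slowly, so the theorem does not predict the value 0.89 at the sizes simulated in [1], where one lateral direction had free boundaries. It also leaves open the algebraic exponent of the rough phase and the corresponding threshold for fuse-network cracks.
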